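\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{facts}[theorem]{Facts}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\cf}{\operatorname{cf}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\uhr}{\upharpoonright}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Y}{\mathcal{Y}}

\title{Prediction principles below $0^\sharp$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{03E05, 03E35, 03E45, 03E55}
\keywords{Diamond, weak diamond, approximating diamond, inaccessible cardinal, covering lemma, Silver machine}

\begin{document}

\begin{abstract}
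We prove that if $0^\sharp$ does not exist, then $\Diamond_\lambda$ holds at all but finitely many strongly inaccessible cardinals $\lambda$, whether or not they are Mahlo. More generally, $\Diamond_\lambda$ is then equivalent to $2^{<\lambda}=\lambda$ for all but finitely many regular uncountable $\lambda$. Under the same assumption, the approximating diamond of Ben-Neria and Zhang holds at every strongly inaccessible cardinal, with no exceptions. We also determine when cardinal arithmetic decides the weak diamond at a weakly inaccessible cardinal which is not strong limit.
\end{abstract}

\maketitle

\section{Introduction}

Let $\lambda$ be a regular uncountable cardinal and let $S\subseteq\lambda$. Jensen's principle $\Diamond(S)$, from \cite{Jen72}, asks for sets $B_\delta\subseteq\delta$ ($\delta\in S$) such that each $A\subseteq\lambda$ satisfies $A\cap\delta=B_\delta$ for stationarily many $\delta\in S$. We write $\Diamond_\lambda$ for $\Diamond(\lambda)$. It implies the following principle of Devlin and Shelah \cite{DS}.

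\begin{definition}[Weak diamond]
$\Phi_\lambda$ holds if to each $c:{}^{<\lambda}2\to 2$ one can assign $g\in{}^\lambda 2$ so that, for all $f\in{}^\lambda 2$, the equality $c(f\uhr\alpha)=g(\alpha)$ holds on a stationary set of $\alpha<\lambda$.
\end{definition}

At successor cardinals both principles are statements of cardinal arithmetic. If $\lambda>\aleph_1$ is a successor, then $\Diamond_\lambda$ is equivalent to $2^{<\lambda}=\lambda$ by Shelah \cite{Sh}, and $\Phi_\lambda$ is equivalent to $2^{<\lambda}<2^\lambda$ (see \cite{DS,BGH}).

A strongly inaccessible cardinal satisfies both arithmetic conditions, but it need not satisfy either principle. Woodin, in unpublished work, used Radin forcing to make $\Diamond_\lambda$ fail at such a cardinal. Ben-Neria, Garti and Hayut \cite{BGH} did the same for $\Phi_\lambda$, and Golshani \cite{Go} arranged that $\lambda$ is the least inaccessible. A second construction, with overlapping extenders, is due to Ben-Neria and Zhang \cite{BNZ}. All of these start from hypotheses well beyond a measurable cardinal.

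At Mahlo cardinals it is known that large cardinals are needed. Jensen \cite{Jen91} derived $0^\sharp$ from the failure of diamond at a Mahlo cardinal, and Zeman \cite{Ze} obtained many measurable cardinals of high Mitchell order in the core model. For inaccessible cardinals which are not Mahlo, we know of no earlier lower bound beyond the inaccessibles themselves. Garti and Shelah ask for the consistency strength in this case \cite[Question 1.10]{GS}.

Our main result gives such a bound. It extends Shelah's characterization of the diamond to limit cardinals, up to a finite error.

\begin{theorem}[Diamond and cardinal arithmetic]\label{thmA}
Assume that $0^\sharp$ does not exist. Then
\[
\Diamond_\lambda\iff 2^{<\lambda}=\lambda
\]
for all but finitely many regular uncountable cardinals $\lambda$. In particular, if the diamond or the weak diamond fails at infinitely many strongly inaccessible cardinals, then $0^\sharp$ exists.
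\end{theorem}

The finite bound is on the class of all exceptions, not just on those below a given cardinal. We do not know whether an exception other than $\aleph_1$ can occur. So the question of Garti and Shelah remains open for the full diamond at one cardinal.

We do obtain a lower bound at one cardinal for a consequence of the diamond. Ben-Neria and Zhang \cite{BNZ} introduced the approximating diamond $\Diamond_{\vec\beth}(\lambda)$, whose definition is recalled in Section \ref{secapprox}. They showed that it fails in Woodin's model, and their own construction violates the diamond by violating this principle.

\begin{theorem}[No exceptions for the approximating diamond]\label{thmB}
If $0^\sharp$ does not exist, then $\Diamond_{\vec\beth}(\lambda)$ holds at every strongly inaccessible cardinal $\lambda$.
\end{theorem}

Finally, suppose that $\lambda$ is weakly but not strongly inaccessible, and that the continuum function is not eventually constant below $\lambda$. Here $\Phi_\lambda$ can hold \cite[Section 4]{BGH} and it can fail \cite{GS}, and one inaccessible cardinal suffices for either. Both models satisfy $2^\lambda=(2^{<\lambda})^+$. We show in Section \ref{secweak} that, in the absence of $0^\sharp$, this equality is necessary for the failure.

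The tools are Jensen's covering lemma and a Silver machine. Several ideas are borrowed. Guesses attached to the level of $L$ at which an ordinal becomes singular are in the spirit of Jensen's and Zeman's work on Mahlo cardinals. The observation that one level of $L$ can control the traces of a hull on almost all members of a sequence of regular cardinals underlies the work of Foreman and Magidor on mutual stationarity in $L$ \cite{FM}, and the fine structural scales studied in \cite{AB}. Lemma \ref{toDiamond} adapts the argument of \cite{Sh}, in a form close to that of Rinot \cite{Ri}. The proof in Section \ref{secweak} is the coding argument of \cite{DS} with one more parameter.

We write $E^\lambda_\theta$ for $\{\delta<\lambda:\cf(\delta)=\theta\}$, and $\pi[A]$ for the image of $A$ under $\pi$. Successors of cardinals are computed in $V$ unless indicated otherwise.

\section{Hulls and covering}

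We use the covering lemma in the following form; see \cite[Chapter V]{De}.

\begin{facts}[Jensen]\label{cover}
Assume that $0^\sharp$ does not exist.
\begin{enumerate}
\item Every set $X\subseteq L$ is contained in some $Y\in L$ with $|Y|\le|X|+\aleph_1$.
\item If $\mu$ is a singular cardinal then $(\mu^+)^L=\mu^+$. If $\mu$ is also strong limit then $2^\mu=\mu^+$.
\end{enumerate}
\end{facts}

A \emph{Silver machine} is a sequence $\la h_n:n<\omega\ra$, definable in $L$, where $h_n$ is a partial function from $k_n$-tuples of ordinals to ordinals. Let
\[
M^\alpha=(\alpha,<,h_n\cap\alpha^{k_n+1})_{n<\omega},
\]
and let $H^\alpha(A)$ be the closure of $A\cap\alpha$ under the functions of $M^\alpha$. We apply this operation only to constructible sets $A$. The following is proved in \cite[Chapter IX]{De}.

\begin{facts}[Silver]\label{machine}
There is a Silver machine with these properties.
\begin{enumerate}
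\item \emph{Condensation.} If $X=H^\alpha(A)$, then the increasing enumeration $\pi:\bar\alpha\to X$ is an isomorphism from $M^{\bar\alpha}$ onto the substructure of $M^\alpha$ with universe $X$.
\item \emph{Finiteness.} For each $\alpha$ there is a finite $F_\alpha\subseteq\alpha$ such that $H^{\alpha+1}(A)\subseteq H^\alpha(A\cup F_\alpha)\cup\{\alpha\}$ for all $A$.
\item \emph{Skolem property.} If an ordinal $\xi$ is definable in $L_\gamma$ from a finite set $s$ of ordinals, then $\xi\in H^\alpha(s\cup\{\gamma\})$ for all large enough $\alpha$.
\end{enumerate}
\end{facts}

Fix such a machine. The letters $p,q$ always denote finite sets of ordinals, and we abbreviate
\[
H^\alpha_\gamma(p)=H^\alpha((\gamma+1)\cup p).
\]
Clearly $|H^\alpha(A)|\le|A|+\aleph_0$. We record four more immediate consequences.

\begin{enumerate}
\item[(H1)] If $\beta\le\alpha$ and $A\cap\beta\subseteq H^\alpha(B)$, then $H^\beta(A)\subseteq H^\alpha(B)$. If $\alpha$ is a limit, each finite subset of $H^\alpha(A)$ is contained in $H^\beta(A_0)$ for some $\beta<\alpha$ and some finite $A_0\subseteq A$.
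\item[(H2)] Let $\pi:\bar\alpha\to H^\alpha(A)$ be the increasing enumeration. Then $\pi[H^{\bar\alpha}(B)]=H^\alpha(\pi[B])$ for $B\subseteq\bar\alpha$. Also $\pi[H^{\bar\beta}(B)]=H^{\pi(\bar\beta)}(\pi[B])$ for $B\subseteq\bar\beta<\bar\alpha$.
\item[(H3)] If $G\in L$ is an ordinal-valued function on a set of finite sequences of ordinals, then there are $\beta$ and $q\subseteq\beta$ such that $G(\xi_1,\dots,\xi_k)\in H^\beta(\{\xi_1,\dots,\xi_k\}\cup q)$ throughout the domain of $G$.
\item[(H4)] Let $\mu$ be an infinite cardinal, $\beta>\mu$ and $q\subseteq\beta$. Let $\pi:\bar\beta\to H^\beta_\mu(q)$ be the increasing enumeration, and put $\bar q=\pi^{-1}[q]$. Then $\bar\beta<\mu^+$ and $H^{\bar\beta}_\mu(\bar q)=\bar\beta$. For every $\gamma\le\mu$, the sets $H^{\bar\beta}(\gamma\cup\bar q)$ and $H^\beta(\gamma\cup q)$ have the same order type and the same intersection with $\mu$.
\end{enumerate}

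For (H3), note that $G$ is definable from one ordinal in some $L_\gamma$, and apply the Skolem property. Clause (H4) follows from (H2), since $\pi$ is the identity on $\mu+1$. We call $(\bar\beta,\bar q)$ the \emph{$\mu$-reduction} of $(\beta,q)$.

\begin{definition}[Closed ordinals]
Let $\mu$ be a singular cardinal. A limit ordinal $\nu\in(\mu,\mu^+)$ is \emph{$\mu$-closed} if for every $\xi<\nu$ there are $\beta<\nu$ and $q\subseteq\beta$ with $\xi\subseteq H^\beta_\mu(q)$.
\end{definition}

\begin{lemma}[The collapsing level]\label{level}
Assume that $0^\sharp$ does not exist, and let $\mu$ be a singular cardinal. Then the $\mu$-closed ordinals form a club in $\mu^+$. If $\nu$ is $\mu$-closed, there is a least ordinal $\alpha=\alpha(\mu,\nu)$ such that $\otp H^\alpha_\mu(p)\ge\nu$ for some $p$. It has the following properties.
\begin{enumerate}
\item[$(a)$] $\alpha\geq\nu$, and $H^\alpha_\mu(p)=\alpha$ for some $p\subseteq\alpha\setminus(\mu+1)$.
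\item[$(b)$] If $\mu<\beta<\alpha$ and $q\subseteq\beta$, then the $\mu$-reduction $(\bar\beta,\bar q)$ of $(\beta,q)$ has $\bar\beta<\nu$.
\item[$(c)$] $\alpha$ is a limit ordinal and $\cf(\alpha)=\cf(\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $0<\xi<\mu^+$. Since $(\mu^+)^L=\mu^+$, there is a constructible map from $\mu$ onto $\xi$. By (H3), $\xi\subseteq H^\beta_\mu(q)$ for some $\beta>\mu$ and $q\subseteq\beta$. The enumeration of this hull is the identity on $\xi$, so after passing to the $\mu$-reduction we may assume that $\beta<\mu^+$. It follows that the $\mu$-closed ordinals form a club, and that $\alpha(\mu,\nu)$ exists.

Obviously $\alpha\ge\nu$. Let $q\subseteq\alpha$ satisfy $\otp H^\alpha_\mu(q)\geq\nu$, and let $(\bar\alpha,\bar q)$ be the $\mu$-reduction of $(\alpha,q)$. Then $H^{\bar\alpha}_\mu(\bar q)=\bar\alpha\ge\nu$, so $\bar\alpha=\alpha$ by minimality. Thus $p=\bar q\setminus(\mu+1)$ is as in $(a)$. Clause $(b)$ is the minimality of $\alpha$.

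If $\alpha=\beta+1$, then $H^\alpha_\mu(p)\subseteq H^\beta_\mu(p\cup F_\beta)\cup\{\beta\}$. The latter set has order type below $\nu$, because $\nu$ is a limit. This is impossible, so $\alpha$ is a limit.

The map $\beta\mapsto\otp H^\beta_\mu(p)$ is nondecreasing from $\alpha$ into $\nu$. To finish $(c)$ it suffices to see that it is cofinal. Given $\xi<\nu$, choose $\beta_0<\nu$ and $q\subseteq\beta_0$ with $\xi\subseteq H^{\beta_0}_\mu(q)$. By $(a)$ and (H1) there is $\beta\in[\beta_0,\alpha)$ with $q\subseteq H^\beta_\mu(p)$. Then $\xi\subseteq H^\beta_\mu(p)$.
\end{proof}

\section{Diamond at all but finitely many inaccessible cardinals}

We attach to each limit ordinal a small family of subsets. The family does not depend on the cardinal at which we are trying to guess.

\begin{definition}[The canonical guesses]\label{guesses}
Let $\delta$ be a limit ordinal. Let $\sigma(\delta)$ be the least $\alpha$ such that $H^\alpha(\rho\cup q)\cap\delta$ is unbounded in $\delta$ for some $\rho<\delta$ and some $q$. Put
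\[
\Y_\delta=\{H^{\sigma(\delta)}(\rho\cup q)\cap\delta:\rho<\delta,\ q\subseteq\sigma(\delta)\}.
\]
If there is no such $\alpha$, put $\Y_\delta=\{\varnothing\}$.
\end{definition}

Suppose that $q$ witnesses the definition of $\sigma(\delta)$. By (H2), the order type of $H^{\sigma(\delta)}(\delta\cup q)$ also has the defining property, and so equals $\sigma(\delta)$. Hence $|\Y_\delta|\le|\delta|$. If $\delta$ is an uncountable cardinal, then every member of $\Y_\delta$ has size less than $\delta$.

The next theorem is the main step.

\begin{theorem}[Simultaneous guessing]\label{simul}
Assume that $0^\sharp$ does not exist. Let $\theta$ be a regular uncountable cardinal, and let $\la\lambda_n:n<\omega\ra$ be an increasing sequence of regular cardinals above $\theta$. For each $n$ let $W_n$ be unbounded in $\lambda_n$, and let $C_n$ be a club in $\lambda_n$.

Then for all but finitely many $n$ there are $\delta\in C_n\cap E^{\lambda_n}_\theta$ and $y\in\Y_\delta$ such that $\sup(W_n\cap y)=\delta$.
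\end{theorem}

\begin{proof}
Put $\mu=\sup_n\lambda_n$ and $\lambda_{-1}=0$. Note that $\lambda_0\ge\omega_2$. By recursion on $\zeta<\theta$ we choose a $\mu$-closed ordinal $\nu_\zeta$ and, for each $n$, a club $C^\zeta_n\subseteq C_n$ and ordinals $\delta^\zeta_n\in C^\zeta_n$ and $w^\zeta_n\in W_n$. The requirements are as follows.
\begin{enumerate}
\item[(i)] If $\zeta<\zeta'$, then $\nu_\zeta<\nu_{\zeta'}$, $C^{\zeta'}_n\subseteq C^\zeta_n$ and $\lambda_{n-1}<\delta^\zeta_n<w^\zeta_n<\delta^{\zeta'}_n$.
\item[(ii)] Let $\beta<\nu_\zeta$ and $q\subseteq\beta$. For all but finitely many $n$, every $\gamma\in C^\zeta_n$ satisfies $H^\beta(\gamma\cup q)\cap\lambda_n\subseteq\gamma$.
\item[(iii)] There are $\beta_\zeta<\nu_{\zeta+1}$ and $q_\zeta\subseteq\beta_\zeta$ with $\{w^\zeta_n:n<\omega\}\subseteq H^{\beta_\zeta}(\omega_2\cup q_\zeta)$.
\end{enumerate}

Suppose that $\nu_\zeta$ has been chosen. List the pairs $(\beta,q)$ of (ii) in order type $\mu$. For each pair, the ordinals $\gamma<\lambda_n$ with $H^\beta(\gamma\cup q)\cap\lambda_n\subseteq\gamma$ form a club. Let $C^\zeta_n$ be the intersection of the first $\lambda_{n-1}$ of these clubs with $C_n$ and with the clubs $C^{\zeta'}_n$ for $\zeta'<\zeta$. Then choose $\delta_n^\zeta$ and $w_n^\zeta$ as in (i).

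Next cover $\{w^\zeta_n:n<\omega\}$ by a constructible subset of $\mu$ of size at most $\aleph_1$. Its increasing enumeration is a constructible function whose domain is below $\omega_2$. By (H3) and (H4) there is a pair $(\beta_\zeta,q_\zeta)$ as in (iii) with $\beta_\zeta<\mu^+$. Choose $\nu_{\zeta+1}$ above $\beta_\zeta$ and $\nu_\zeta$. At limit stages let $\nu_\zeta$ be the supremum of the earlier values.

The ordinal $\nu=\sup_{\zeta<\theta}\nu_\zeta$ is $\mu$-closed and has cofinality $\theta$. Let $\alpha=\alpha(\mu,\nu)$. By Lemma \ref{level}, $\cf(\alpha)=\theta$, and there is $p\subseteq\alpha$ with $\mu\in p$ and
\[
H^\alpha(\mu\cup p)=\alpha.
\]
We now use the pigeonhole principle twice, each time because $\theta$ is regular and uncountable.

First, each $q_\zeta$ is contained in $H^\alpha(\lambda_m\cup p)$ for some $m$. Fix $m$ which works for all $\zeta$ in an unbounded set $I\subseteq\theta$. By (iii) and (H1),
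\begin{equation}\label{eqcover}
w^\zeta_n\in H^\alpha(\lambda_m\cup p)\qquad\text{for all }\zeta\in I\text{ and }n<\omega.
\end{equation}

Second, let $\max(p)<\beta<\alpha$. By Lemma \ref{level}$(b)$, requirement (ii) applies to the $\mu$-reduction of $(\beta,p)$ at some stage $\zeta(\beta)<\theta$. By (H4) there is therefore $n(\beta)<\omega$ such that
\begin{equation}\label{eqclosed}
H^\beta(\gamma\cup p)\cap\lambda_n\subseteq\gamma\qquad\text{for all }n\ge n(\beta)\text{ and }\gamma\in C^{\zeta(\beta)}_n.
\end{equation}
Fix $n^*>m$ such that $n(\beta)\le n^*$ for unboundedly many $\beta<\alpha$.

Let $n\ge n^*$, and put $\delta=\sup_{\zeta<\theta}\delta^\zeta_n=\sup_{\zeta<\theta}w^\zeta_n$. Then $\delta\in C_n\cap E^{\lambda_n}_\theta$ and $\lambda_m<\delta$. We claim that
\begin{equation}\label{eqbounded}
H^\beta(\gamma\cup p)\cap\delta\text{ is bounded in }\delta\qquad\text{for all }\beta<\alpha\text{ and }\gamma<\delta.
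\end{equation}
Indeed, by increasing $\beta$ we may assume that $n(\beta)\le n^*$. By increasing $\gamma$ we may assume that $\gamma=\delta^\zeta_n$ for some $\zeta\ge\zeta(\beta)$. Now apply \eqref{eqclosed}.

Let $\pi:\bar\alpha\to H^\alpha(\delta\cup p)$ be the increasing enumeration, and let $\bar p=\pi^{-1}[p]$. Since $\pi$ is the identity on $\delta$, (H2) gives
\[
y:=H^{\bar\alpha}(\lambda_m\cup\bar p)\cap\delta=H^\alpha(\lambda_m\cup p)\cap\delta.
\]
By \eqref{eqcover}, $\sup(W_n\cap y)=\delta$. In particular $\sigma(\delta)\le\bar\alpha$.

Suppose that $\bar\beta<\bar\alpha$, $\rho<\delta$ and $\bar q\subseteq\bar\beta$. The finite set $\pi[\bar q]$ lies in $H^\alpha(\delta\cup p)$. So there are $\beta\in[\pi(\bar\beta),\alpha)$ and $\gamma\in[\rho,\delta)$ with $\pi[\bar q]\subseteq H^\beta(\gamma\cup p)$. By (H1) and (H2),
\[
\pi[H^{\bar\beta}(\rho\cup\bar q)]\subseteq H^\beta(\gamma\cup p).
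\]
By \eqref{eqbounded}, $H^{\bar\beta}(\rho\cup\bar q)\cap\delta$ is bounded in $\delta$. Hence $\sigma(\delta)=\bar\alpha$, and $y\in\Y_\delta$.
\end{proof}

Say that a regular cardinal $\lambda>\theta$ is \emph{$\theta$-guessing} if, for every unbounded $W\subseteq\lambda$ and every club $C\subseteq\lambda$, there are $\delta\in C\cap E^\lambda_\theta$ and $y\in\Y_\delta$ with $\sup(W\cap y)=\delta$.

\begin{lemma}[From guessing to diamond]\label{toDiamond}
Suppose that $\lambda$ is weakly inaccessible and $\theta$-guessing, and that $2^{<\lambda}=\lambda$. Then $\Diamond(E^\lambda_\theta)$ holds.
\end{lemma}

\begin{proof}
Let $S$ be the set of uncountable cardinals in $E^\lambda_\theta$. For $\delta\in S$ write $\Y_\delta=\{y^i_\delta:i<\delta\}$, allowing repetitions. Let $\la(\gamma_\xi,X_\xi):\xi<\lambda\ra$ list, without repetitions, all pairs $(\gamma,X)$ with $\gamma<\lambda$ and $X\subseteq\gamma\times\gamma\times\gamma$. Put
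\[
X_\xi^{i,\varepsilon}=\{\beta:(i,\varepsilon,\beta)\in X_\xi\}.
\]

Assume that $\Diamond(E^\lambda_\theta)$ fails. For each $i<\lambda$ we define sets $A_{i,\varepsilon}\subseteq\lambda$ and clubs $C_{i,\varepsilon}$ by recursion on $\varepsilon<\lambda$. For $\delta\in S$ above $i$, let $z^{i,\varepsilon}_\delta$ be the set of all $\xi\in y^i_\delta$ such that
\[
X_\xi^{i,\varepsilon'}=A_{i,\varepsilon'}\cap\gamma_\xi\qquad\text{whenever }\varepsilon'<\varepsilon\text{ and }i,\varepsilon'<\gamma_\xi.
\]
Let
\[
B^{i,\varepsilon}_\delta=\delta\cap\bigcup\{X_\xi^{i,\varepsilon}:\xi\in z^{i,\varepsilon}_\delta\}.
\]
These sets do not form a diamond sequence. So we may choose $A_{i,\varepsilon}$ and $C_{i,\varepsilon}$ such that $A_{i,\varepsilon}\cap\delta\ne B^{i,\varepsilon}_\delta$ for all $\delta\in C_{i,\varepsilon}\cap S$ above $i$.

Let $A=\{(i,\varepsilon,\beta):\beta\in A_{i,\varepsilon}\}$. For $\gamma<\lambda$ let $e(\gamma)$ be the index of the pair $(\gamma,A\cap(\gamma\times\gamma\times\gamma))$, and let $W=e[\lambda]$. This set is unbounded, as $e$ is injective. Let $C$ be the club of uncountable cardinals $\delta<\lambda$ such that $\delta\in C_{i,\varepsilon}$ for all $i,\varepsilon<\delta$, and $\sup e[\gamma]<\delta$ for all $\gamma<\delta$.

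Choose $\delta\in C\cap S$ and $i<\delta$ with $\sup(W\cap y^i_\delta)=\delta$. By the choice of $C$, the set $\Gamma=\{\gamma:e(\gamma)\in y^i_\delta\}$ is not bounded below $\delta$. Moreover, $e[\Gamma]\subseteq z^{i,\varepsilon}_\delta$ for every $\varepsilon$.

The sets $z^{i,\varepsilon}_\delta$ decrease with $\varepsilon$, and $|y^i_\delta|<\delta$. Hence $z^{i,\varepsilon}_\delta=z^{i,\varepsilon+1}_\delta$ for some $\varepsilon<\delta$. For each $\xi$ in this set, $X^{i,\varepsilon}_\xi$ is either empty or equal to $A_{i,\varepsilon}\cap\gamma_\xi$. So $B^{i,\varepsilon}_\delta\subseteq A_{i,\varepsilon}\cap\delta$. Conversely, given $\beta\in A_{i,\varepsilon}\cap\delta$, choose $\gamma\in\Gamma$ above $i$, $\varepsilon$ and $\beta$. Then $\beta\in X^{i,\varepsilon}_{e(\gamma)}$, so $\beta\in B^{i,\varepsilon}_\delta$. Thus $B^{i,\varepsilon}_\delta=A_{i,\varepsilon}\cap\delta$, contrary to $\delta\in C_{i,\varepsilon}$.
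\end{proof}

\begin{theorem}[Finitely many exceptions]\label{finite}
Assume that $0^\sharp$ does not exist, and let $\theta$ be regular and uncountable. Then there are only finitely many weakly inaccessible cardinals $\lambda>\theta$ such that $2^{<\lambda}=\lambda$ and $\Diamond(E^\lambda_\theta)$ fails. None of them is weakly Mahlo.
\end{theorem}

\begin{proof}
By Lemma \ref{toDiamond}, no such $\lambda$ is $\theta$-guessing. If there were infinitely many, the first $\omega$ of them, with witnesses $W_n$ and $C_n$, would contradict Theorem \ref{simul}.

Suppose that $\lambda$ is weakly Mahlo, and that $W$ and $C$ witness that it is not $\theta$-guessing. Choose increasing regular cardinals $\lambda_n\in(\theta,\lambda)$ which are limit points of both $W$ and $C$. The sets $W\cap\lambda_n$ and $C\cap\lambda_n$ again contradict Theorem \ref{simul}.
\end{proof}

For Mahlo cardinals, the last clause recovers Jensen's theorem.

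\begin{proof}[Proof of Theorem \ref{thmA}]
The diamond always implies $2^{<\lambda}=\lambda$. The converse holds at successor cardinals above $\aleph_1$ by \cite{Sh}. It holds at all but finitely many weakly inaccessible cardinals by Theorem \ref{finite}, applied with $\theta=\omega_1$. For the last assertion, recall that $\Diamond_\lambda$ implies $\Phi_\lambda$.
\end{proof}

\section{Approximating diamond at every inaccessible cardinal}\label{secapprox}

The following is the principle $\Diamond_{\vec\beth}(\lambda)$ of \cite{BNZ}. For ordinal-valued functions $g,f$ on a limit ordinal $\mu$, write $g<^*f$ if $g(\gamma)<f(\gamma)$ holds on a final segment of $\mu$ when $\cf(\mu)=\omega$, and on a club of $\mu$ when $\cf(\mu)>\omega$.

\begin{definition}[Approximating diamond]
Let $\lambda$ be strongly inaccessible. Then $\Diamond_{\vec\beth}(\lambda)$ holds if there are functions $g_\mu\in\prod_{\gamma<\mu}2^{|\gamma|}$, for limit $\mu<\lambda$, such that for every $f\in\prod_{\gamma<\lambda}2^{|\gamma|}$ the set $\{\mu<\lambda:g_\mu\not<^*f\uhr\mu\}$ is stationary.
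\end{definition}

This follows from $\Diamond_\lambda$, so by Theorem \ref{finite} we need only treat cardinals which are not Mahlo. In this case we prove more: the guesses can be placed at points of countable cofinality, and no assumption on cardinal arithmetic is needed.

Until the end of the proof of Theorem \ref{approx}, assume that $0^\sharp$ does not exist, that $\lambda$ is weakly inaccessible, and that $D\subseteq\lambda$ is a club consisting of singular cardinals. Let $S$ be the set of limit points of $D$ of countable cofinality. For $\gamma\in D$ put
\[
f_{\beta,q}(\gamma)=\otp H^\beta_\gamma(q)<\gamma^+.
\]
By (H4), the restriction of $f_{\beta,q}$ to $D\cap\mu$ is unchanged when $(\beta,q)$ is replaced by its $\mu$-reduction.

\begin{lemma}[Bounding]\label{bound}
For every $r\in\prod_{\gamma\in D}\gamma^+$ and every $\mu\in D$ there are $\beta<\mu^+$ and $q\subseteq\beta$ such that $r(\gamma)\le f_{\beta,q}(\gamma)$ for all $\gamma\in D\cap\mu$.
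\end{lemma}

\begin{proof}
Call $F$ a \emph{bound} if $F\in L$ is a function whose domain is an ordinal, and $F(\gamma)<(\gamma^+)^L$ for each $\gamma\in\dom(F)$. Here $(\gamma^+)^L$ is the least cardinal of $L$ above $\gamma$. We show by induction on $\mu\in D$ that some bound $F$ with domain $\mu+1$ satisfies $r\le F$ on $D\cap(\mu+1)$.

We can always put $F(\mu)=r(\mu)$, since $(\mu^+)^L=\mu^+$. If $\mu$ is not a limit point of $D$, fill in the other values using the bound for the previous point of $D$, if any, and zeros.

Otherwise let $\la\mu_i:i<\cf(\mu)\ra$ be increasing and cofinal in $D\cap\mu$, with $\mu_0>(\cf(\mu)+\aleph_1)^+$. This is possible because $\mu$ is singular. Let $F_i$ be a bound for $\mu_i$. By covering there is a set $Z\in L$ of bounds which contains every $F_i$ and has size at most $\cf(\mu)+\aleph_1$. Then $|Z|^L<\mu_0$. Let $F$ agree with $F_0$ on $\mu_0+1$, and for $\mu_0<\gamma<\mu$ put
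\[
F(\gamma)=\sup\{F'(\gamma):F'\in Z,\ \gamma\in\dom(F')\}.
\]
This is below $(\gamma^+)^L$ by the regularity of that cardinal in $L$. The induction is complete.

Now fix $\mu$ and such a bound $F$. In $L$, choose a function $G$ so that $G(\gamma,\cdot)$ is a partial map from $\gamma$ onto $F(\gamma)$ for each $\gamma<\mu$. By (H3) there are $\beta>\mu$ and $q\subseteq\beta$ with $F(\gamma)\subseteq H^\beta_\gamma(q)$ for all $\gamma<\mu$. The $\mu$-reduction of $(\beta,q)$ is as required.
\end{proof}

\begin{theorem}[Approximation at countable cofinality]\label{approx}
There are functions $g_\mu\in\prod_{\gamma\in D\cap\mu}\gamma^+$, for $\mu\in S$, with the following property. For every $r\in\prod_{\gamma\in D}\gamma^+$ there are stationarily many $\mu\in S$ such that $r(\gamma)\le g_\mu(\gamma)$ for unboundedly many $\gamma\in D\cap\mu$.
\end{theorem}

\begin{proof}
Assume not. We define $\nu_\zeta\in\prod_{\gamma\in D}\gamma^+$ and clubs $C_\zeta\subseteq\lambda$, by recursion on $\zeta<\omega_1$, so that the following hold.
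\begin{enumerate}
\item[(i)] For $\mu\in D$, the ordinals $\nu_\zeta(\mu)$ are $\mu$-closed and increase strictly with $\zeta$.
\item[(ii)] For $\mu\in D$ there are $\beta<\nu_{\zeta+1}(\mu)$ and $q\subseteq\beta$ such that $\nu_\zeta\le f_{\beta,q}$ on $D\cap\mu$.
\item[(iii)] If $\mu\in C_\zeta\cap S$, $\beta<\nu_\zeta(\mu)$ and $q\subseteq\beta$, then $f_{\beta,q}(\gamma)<\nu_{\zeta+1}(\gamma)$ for all large enough $\gamma\in D\cap\mu$.
\end{enumerate}

Start with any $\nu_0$ satisfying (i), and take suprema at limit stages. Given $\nu_\zeta$ and $\mu\in S$, list the functions $f_{\beta,q}$ with $\beta<\nu_\zeta(\mu)$ and $q\subseteq\beta$ as $\la f^\mu_i:i<\mu\ra$. Put $g_\mu(\gamma)=\sup_{i<\gamma}f^\mu_i(\gamma)<\gamma^+$. By our assumption there are $r$ and a club $C_\zeta$ such that $g_\mu<r$ on a final segment of $D\cap\mu$, for every $\mu\in C_\zeta\cap S$. For $\mu\in D$ choose a $\mu$-closed ordinal $\nu_{\zeta+1}(\mu)$ above $\nu_\zeta(\mu)$, above $r(\mu)$, and above the ordinal $\beta$ which Lemma \ref{bound} provides for $\nu_\zeta$ and $\mu$.

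For $\mu\in D$ let $\nu(\mu)=\sup_{\zeta<\omega_1}\nu_\zeta(\mu)$ and $\alpha_\mu=\alpha(\mu,\nu(\mu))$. By Lemma \ref{level}, $\cf(\alpha_\mu)=\omega_1$. The finite sets of ordinals are well-ordered by
\[
p\prec q\iff p\neq q\text{ and }\max(p\mathbin{\triangle}q)\in q.
\]
Let $p_\mu$ be the $\prec$-least $p\subseteq\alpha_\mu\setminus(\mu+1)$ with $H^{\alpha_\mu}_\mu(p)=\alpha_\mu$. Put $C=\bigcap_{\zeta<\omega_1}C_\zeta$.

\begin{claim}[Condensation to earlier points]\label{cond}
For each $\mu\in C\cap S$ there is $t(\mu)<\mu$ such that
\[
\otp H^{\alpha_\mu}_\gamma(p_\mu\cup\{\mu\})=\alpha_\gamma\qquad\text{for all }\gamma\in D\cap(t(\mu),\mu).
\]
\end{claim}

\begin{proof}
Write $\alpha=\alpha_\mu$ and $p=p_\mu\cup\{\mu\}$, so that $H^\alpha(\mu\cup p)=\alpha$.

Let $\max(p)<\beta<\alpha$. Apply (iii) to the $\mu$-reduction of $(\beta,p)$, using Lemma \ref{level}$(b)$. We get $f_{\beta,p}(\gamma)<\nu(\gamma)$ for all $\gamma\in D\cap\mu$ above some threshold. Since $\cf(\alpha)=\omega_1$ and $\cf(\mu)=\omega$, one threshold $t_0<\mu$ works for unboundedly many $\beta$. As $f_{\beta,p}(\gamma)$ is nondecreasing in $\beta$,
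\begin{equation}\label{equp}
\otp H^\beta_\gamma(p)<\nu(\gamma)\qquad\text{for all }\beta<\alpha\text{ and }\gamma\in D\cap(t_0,\mu).
\end{equation}

Next let $\zeta<\omega_1$, and take $\beta,q$ from (ii). We have $\beta<\alpha$, and $q\subseteq H^\alpha_\gamma(p)$ for all large enough $\gamma<\mu$. For such $\gamma\in D$, (H1) gives $H^\beta_\gamma(q)\subseteq H^\alpha_\gamma(p)$, and hence $\nu_\zeta(\gamma)\le\otp H^\alpha_\gamma(p)$. Again one threshold $t_1<\mu$ works for unboundedly many $\zeta$. Therefore
\begin{equation}\label{eqdown}
\otp H^\alpha_\gamma(p)\ge\nu(\gamma)\qquad\text{for all }\gamma\in D\cap(t_1,\mu).
\end{equation}

Put $t(\mu)=\max\{t_0,t_1\}$ and fix $\gamma\in D\cap(t(\mu),\mu)$. Let $\pi:\bar\alpha\to H^\alpha_\gamma(p)$ be the increasing enumeration. By (H2) and \eqref{eqdown}, $H^{\bar\alpha}_\gamma(\pi^{-1}[p])=\bar\alpha\ge\nu(\gamma)$. So $\alpha_\gamma\le\bar\alpha$.

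If $\bar\beta<\bar\alpha$ and $\bar q\subseteq\bar\beta$, then by (H1) and (H2) there is $\beta<\alpha$ with $\pi[H^{\bar\beta}_\gamma(\bar q)]\subseteq H^\beta_\gamma(p)$. By \eqref{equp}, $\otp H^{\bar\beta}_\gamma(\bar q)<\nu(\gamma)$. Hence $\alpha_\gamma=\bar\alpha$.
\end{proof}

By Fodor's lemma there is a stationary $T\subseteq C\cap S$ on which both $t(\mu)$ and $|p_\mu|$ are constant. The constant value of $t(\mu)$ is below $\min(T)$. So for $\gamma<\mu$ in $T$, Claim \ref{cond} provides an increasing enumeration
\[
\pi_{\gamma,\mu}:\alpha_\gamma\to H^{\alpha_\mu}_\gamma(p_\mu\cup\{\mu\}),
\]
which is the identity on $\gamma+1$.

\begin{claim}[The extra parameter is redundant]\label{param}
If $\gamma<\mu$ are in $T$, then $\pi_{\gamma,\mu}[p_\gamma]=p_\mu$ and $\mu\in H^{\alpha_\mu}_\gamma(p_\mu)$.
\end{claim}

\begin{proof}
Write $\pi=\pi_{\gamma,\mu}$ and $q=\pi[p_\gamma]$. The set $\bar p=\pi^{-1}[p_\mu\cup\{\mu\}]$ lies above $\gamma$ and satisfies $H^{\alpha_\gamma}_\gamma(\bar p)=\alpha_\gamma$. So $p_\gamma\preceq\bar p$, and hence $q\preceq p_\mu\cup\{\mu\}$. Comparing the parts above $\mu$, we get $q\setminus(\mu+1)\preceq p_\mu$.

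On the other hand, by (H2), $H^{\alpha_\mu}_\gamma(q)$ is the whole range of $\pi$. In particular it contains $p_\mu$. Thus $H^{\alpha_\mu}_\mu(q\setminus(\mu+1))=\alpha_\mu$, and $p_\mu\preceq q\setminus(\mu+1)$ by minimality.

So $q\setminus(\mu+1)=p_\mu$. Since $|q|=|p_\gamma|=|p_\mu|$, we have $q=p_\mu$. The range of $\pi$ is therefore $H^{\alpha_\mu}_\gamma(p_\mu)$, and it contains $\mu$.
\end{proof}

Let $\gamma_0=\min(T)$, and suppose that $\gamma_0<\gamma<\mu$ with $\gamma,\mu\in T$. Claim \ref{param}, for the pair $\gamma_0<\gamma$, gives $\gamma\in H^{\alpha_\gamma}_{\gamma_0}(p_\gamma)$. Apply $\pi_{\gamma,\mu}$. This map fixes every ordinal up to and including $\gamma$, and it sends $p_\gamma$ to $p_\mu$. By (H2),
\[
\gamma\in H^{\alpha_\mu}_{\gamma_0}(p_\mu).
\]
Thus for each $\mu\in T$, the set $T\cap\mu$ is contained in one hull of size at most $\gamma_0$. This is impossible, since $T$ has order type $\lambda$ and $\gamma_0^+<\lambda$.
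\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
If $\lambda$ is Mahlo, then $\Diamond_\lambda$ holds by Theorem \ref{finite}, and we are done. Otherwise let $D\subseteq\lambda$ be a club of singular strong limit cardinals. By Facts \ref{cover}, $2^\gamma=\gamma^+$ for $\gamma\in D$. Take the functions $g_\mu$ of Theorem \ref{approx} and extend them by zeros outside $D$. For $\mu\notin S$ let $g_\mu$ be identically zero. Given $f\in\prod_{\gamma<\lambda}2^{|\gamma|}$, apply that theorem to $r=f\uhr D$. We obtain stationarily many $\mu$ of countable cofinality with $g_\mu\not<^*f\uhr\mu$.
\end{proof}

\section{Weak diamond at weakly inaccessible cardinals}\label{secweak}

Let $\lambda$ be weakly but not strongly inaccessible. Suppose that the continuum function is not eventually constant below $\lambda$, and put $\mu=2^{<\lambda}$. Then $\lambda=\cf(\mu)<\mu<2^\lambda$ and $\mu^{\aleph_0}=\mu$.

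Let $\chi$ be the least size of a family $\mathcal Z$ of subsets of $\mu$, each of size less than $\mu$, such that every subset of $\mu$ of size at most $\lambda$ is contained in a member of $\mathcal Z$. In Shelah's notation, $\chi={\rm cov}(\mu,\mu,\lambda^+,2)$. The next result is a theorem of ZFC.

\begin{theorem}[Weak diamond from covering]\label{wd}
In this situation, if $\chi^{\aleph_0}<2^\lambda$ then $\Phi_\lambda$ holds.
\end{theorem}

\begin{proof}
Let $c$ witness the failure of $\Phi_\lambda$. Considering $1-g$, we see that for each $g\in{}^\lambda2$ there is $f\in{}^\lambda 2$ with $c(f\uhr\alpha)=g(\alpha)$ on a club.

We first increase the number of colors. Let $\la\cdot,\cdot\ra$ be G\"odel's pairing function. For an infinite cardinal $\alpha<\lambda$ and $\eta\in{}^\alpha2$, define $d(\eta)\in{}^\alpha 2$ by $d(\eta)(i)=c(\eta_i)$, where $\eta_i(\beta)=\eta(\la i,\beta\ra)$ for $\beta<\alpha$. Then:
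\begin{enumerate}
\item[$(*)$] If $x_\alpha\in{}^\alpha2$ for $\alpha<\lambda$, there is $f\in{}^\lambda2$ such that $d(f\uhr\alpha)=x_\alpha$ on a club.
\end{enumerate}
Indeed, for each $i<\lambda$ choose $f_i$ with $c(f_i\uhr\alpha)=x_\alpha(i)$ on a club of $\alpha>i$. Put $f(\la i,\beta\ra)=f_i(\beta)$, and take the diagonal intersection of these clubs.

The set $P$ of finite sequences of members of ${}^{<\lambda}2$ has size $\mu$. So we may regard a family $\mathcal Z$ witnessing the definition of $\chi$ as a family of subsets of $P$. For each $Z\in\mathcal Z$ fix $\gamma_Z<\lambda$ and an injection $e_Z:Z\to{}^{\gamma_Z}2$.

Given $f_0\in{}^\lambda2$, put $C_0=\lambda$, and continue by recursion. Having $f_0,\dots,f_n$ and a club $C_n$, define for $\alpha<\lambda$
\[
b_n(\alpha)=\min(C_n\setminus(\alpha+1)),\qquad s_n(\alpha)=\la f_k\uhr b_n(\alpha):k\le n\ra.
\]
Choose $Z_n\in\mathcal Z$ containing every $s_n(\alpha)$. By $(*)$ there are $f_{n+1}$ and a club $C_{n+1}\subseteq C_n\setminus\gamma_{Z_n}$ such that
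\begin{equation}\label{eqcode}
d(f_{n+1}\uhr\alpha)\uhr\gamma_{Z_n}=e_{Z_n}(s_n(\alpha))\qquad\text{for all }\alpha\in C_{n+1}.
\end{equation}
Let $C=\bigcap_nC_n$. The \emph{code} of $f_0$ is the pair consisting of $\la Z_n:n<\omega\ra$ and $\la f_n\uhr\min(C):n<\omega\ra$. There are at most $\chi^{\aleph_0}\cdot\mu$ codes, which is less than $2^\lambda$. It suffices to show that the code determines $f_0$.

Suppose that $f_0'$ has the same code, and mark the objects constructed from it with primes. We show by induction on $\alpha\in C$ that $\alpha\in C'$ and that $f_n\uhr\alpha=f_n'\uhr\alpha$ for all $n$. This is clear at $\min(C)$ and at limit points of $C$.

Suppose it holds at $\alpha$. By \eqref{eqcode} and the injectivity of $e_{Z_n}$, we have $s_n(\alpha)=s'_n(\alpha)$ for every $n$. So $b_n(\alpha)=b_n'(\alpha)$, and $f_k$ agrees with $f_k'$ below $b_n(\alpha)$ whenever $k\le n$. The ordinal $\sup_nb_n(\alpha)$ is the next point after $\alpha$ in both $C$ and $C'$, so the assertion holds there as well. Hence $f_0=f_0'$.
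\end{proof}

\begin{corollary}[The only room for failure]\label{wdcor}
In this situation, if $0^\sharp$ does not exist and $\Phi_\lambda$ fails, then $2^\lambda=\mu^+$.
\end{corollary}

\begin{proof}
By covering, the constructible subsets of $\mu$ of size at most $\lambda$ form a suitable family $\mathcal Z$. So $\chi\le\mu^+$. By Theorem \ref{wd} and Hausdorff's formula, $\mu<2^\lambda\le(\mu^+)^{\aleph_0}=\mu^+$.
\end{proof}

\section{Conclusions and open problems}

Call a regular cardinal $\lambda$ \emph{critical} if it is as in Section \ref{secweak} and $2^\lambda=(2^{<\lambda})^+$. Our results combine with the known ones as follows.

\begin{corollary}[Prediction and arithmetic below $0^\sharp$]
Assume that $0^\sharp$ does not exist. There is a finite set of weakly inaccessible cardinals, none of them weakly Mahlo, such that every regular $\lambda>\aleph_1$ outside this set satisfies:
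\begin{enumerate}
\item $\Diamond_\lambda$ holds if and only if $2^{<\lambda}=\lambda$.
\item If $\lambda$ is not critical, then $\Phi_\lambda$ holds if and only if $2^{<\lambda}<2^\lambda$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take the finite set of Theorem \ref{finite} for $\theta=\omega_1$. Clause (1) was proved in Section 3. For (2), the implication from $\Phi_\lambda$ to $2^{<\lambda}<2^\lambda$ is in \cite[Section 2]{BGH}. Conversely, assume $2^{<\lambda}<2^\lambda$. If $2^{<\lambda}=2^\kappa$ for some $\kappa<\lambda$, then $\Phi_\lambda$ holds by \cite{DS}; see also \cite[Section 2]{BGH}. Otherwise, either $\lambda$ is strongly inaccessible and (1) applies, or Corollary \ref{wdcor} applies.
\end{proof}

The critical case has to be excluded. The models of \cite[Section 4]{BGH} and \cite{GS} can be obtained by forcing over $L$, and in both of them $\lambda$ is critical. The weak diamond holds in the first and fails in the second.

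The main remaining problem is whether the finite set is ever needed.

\begin{question}
Assume that $0^\sharp$ does not exist. Does $\Diamond_\lambda$ hold at every strongly inaccessible cardinal $\lambda$?
\end{question}

Ben-Neria and Zhang \cite{BNZ} proved that, under GCH, the approximating diamond on singular points of uncountable cofinality implies the full diamond. Theorem \ref{approx} gives the approximating diamond at points of countable cofinality. Under GCH, a positive answer would thus follow from a version of Theorem \ref{approx} for uncountable cofinality and domination modulo clubs. Our proof does not give such a version, because it needs Claim \ref{cond} on a final segment of $D\cap\mu$.

Our lower bounds also stop at $0^\sharp$, whereas Zeman's bound for Mahlo cardinals is much higher.

\begin{question}
Suppose that the diamond fails at infinitely many strongly inaccessible cardinals, or that $\Diamond_{\vec\beth}(\lambda)$ fails at one. Must there be an inner model with a measurable cardinal?
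\end{question}

\end{document}
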